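\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\newtheorem{remarks}[thm]{Remarks}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}\newcommand{\fp}{\mathfrak p}
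\newcommand{\fq}{\mathfrak q}
\newcommand{\sG}{\mathsf G}\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}\newcommand{\sI}{\mathsf I}
\newcommand{\N}{\mathrm N}\newcommand{\e}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\mean}[1]{\langle #1\rangle}
\newcommand{\smat}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator*{\Res}{Res}\DeclareMathOperator*{\Avg}{Avg}

\begin{document}

\title[Ring class characters and their central values]{Ring class characters of large order and their central $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

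\begin{abstract}
Cornut and Vatsal proved Mazur's conjecture that the twists of an elliptic curve by ring class characters of $p$-power conductor generically vanish only to the order dictated by the root number. Their method needs the prime $p$ to be fixed. We obtain the same conclusion for every character of large conductor $c$, prime to the conductor of the curve, whose order exceeds $c^{1-\kappa/\log\log c}$. In particular, for every large prime $p$ it holds for all but a proportion $o(1)$ of the characters of conductor $p$, and this determines the rank over the ring class field of conductor $p$ up to $o(p)$. The main step is an effective equidistribution theorem for finite subgroups of closed horospheres in Bianchi manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Rohrlich \cite{Roh} proved that if $E$ is an elliptic curve over $\Q$ and $p$ is a prime of good reduction, then $L(E,\chi,1)\neq0$ for all but finitely many Dirichlet characters $\chi$ of $p$-power conductor. Chinta \cite{Chi} found a counterpart in which the prime varies: if $p$ is large, then $L(E,\chi,1)\ne0$ for every character modulo $p$ of order greater than $p^{7/8+\epsilon}$ (see \cite{DK} for an improvement). Both proofs average over the Galois conjugates of $\chi$, which is why the order of $\chi$ plays a role.

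We are concerned with the anticyclotomic version of these results. Let $K$ be an imaginary quadratic field with ring of integers $\cO$, discriminant $D<0$ and quadratic character $\chi_K$. We assume throughout that the conductor $N_E$ of $E$ is prime to $D$. For $c\geq1$ prime to $N_E$ put $\cO_c=\Z+c\cO$, and let $K[c]$ be the ring class field, whose Galois group over $K$ is $\Pic(\cO_c)$. A character $\chi$ of $\Pic(\cO_c)$ is called \emph{primitive}, or a \emph{ring class character of conductor $c$}, if it does not factor through $\Pic(\cO_{c'})$ for a proper divisor $c'$ of $c$. The root number of $L(E/K,\chi,s)$ does not depend on $\chi$. It equals
\[
(-1)^r=-\chi_K(N_E),\qquad r\in\{0,1\},
\]
and one would like to know for which $\chi$ we have
\begin{equation}\label{eq:minimal}
\ord_{s=1}L(E/K,\chi,s)=r .
\end{equation}
For $r=1$ this says that the $\chi$-component of a Heegner point is non-zero.

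Mazur conjectured that \eqref{eq:minimal} holds generically when $c$ runs through the powers of a fixed prime $p$. This was proved by Vatsal \cite{Vat1,Vat2} and Cornut \cite{Cor}, see also \cite{CV}, by means of Ratner's theorems for $\SL_2(\Q_p)$. No unipotent flow of this kind is available when, for example, $c$ runs through the primes. Chinta's argument does not carry over either. There are about $c$ characters and the $L$-functions have conductor about $c^4$, so even the average over the whole family is at the edge of the standard analytic methods, and a Galois orbit is smaller still. Nevertheless it is natural to expect the following.

\begin{conjecture}\label{conj}
For every $\epsilon>0$, the equality \eqref{eq:minimal} holds for all but finitely many ring class characters whose conductor $c$ is prime to $N_E$ and whose order is at least $c^\epsilon$.
\end{conjecture}

We prove this for characters of nearly maximal order, for both root numbers and without any condition on the factorization of $c$.

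\begin{thm}[Main Theorem]\label{thm:main}
There are $\kappa>0$ and $c_0$, depending only on $E$ and $K$, with the following property. If $c\geq c_0$ is prime to $N_E$, then \eqref{eq:minimal} holds for every ring class character of conductor $c$ and order at least $c^{1-\kappa/\log\log c}$.
\end{thm}

This range is wide enough to settle the question of generic non-vanishing for prime conductors.

\begin{cor}\label{cor:prime}
There is $\kappa'>0$ such that for every sufficiently large prime $p$ the equality \eqref{eq:minimal} holds for all but $O(p^{1-\kappa'/\log\log p})$ of the $[K[p]:K]\asymp p$ characters of $\Pic(\cO_p)$. If $E$ has no complex multiplication, then
\[
\rank E(K[p])=r\,[K[p]:K]+O\bigl(p^{1-\kappa'/\log\log p}\bigr).
\]
\end{cor}

\begin{remarks}
If the prime factors of $c$ lie in a fixed finite set, then every primitive character has order $\gg c$. So, for the curves and conductors considered here, Theorem~\ref{thm:main} contains the non-vanishing theorem of Cornut and Vatsal. As the hypothesis involves only the order of $\chi$, the theorem also gives simultaneous non-vanishing for any finite set of such curves. We do not reach a range $c^{1-\delta}$ of Chinta's quality, and Conjecture~\ref{conj} remains open.

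Outside towers, earlier work mostly treats class group characters and counts non-vanishing twists without identifying them. A first moment together with subconvexity produces a small power of the discriminant many, see Michel and Venkatesh \cite{MV} for values, Templier \cite{Tem} for derivatives, and \cite{HY} for recent subconvex bounds. For a geometric approach see \cite{BT}.

The average over a Galois orbit is a combination of first moments twisted by ideal classes over which we have no control. For $r=0$, Waldspurger's formula relates such moments to the joint distribution of a CM point and its translate by an ideal class. This is the subject of the mixing conjecture of Michel and Venkatesh, recently proved in qualitative form by K.-S.~Kim \cite{Kim}. We need a rate, and we need derivatives as well as values. We therefore work with the base change of $E$ to $K$ and express each twisted moment by averages over a finite subgroup of a closed horosphere in a Bianchi manifold. The resulting equidistribution statement, Theorem~\ref{thm:equi}, is a non-split analogue of the unipotent mixing problem of Blomer and Michel \cite{BM}.

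The plan of the proof of Theorem~\ref{thm:equi} is taken from \cite{Kim}: one averages over many primes selected by a signed Hecke estimate, bounds high moments, and passes to the finite set by counting pairs. The use of cross pairings and of a tangent lattice in this count is due to W.~Kim, Wieser and Yang \cite{KWY}. We carry these ideas out effectively for divergent orbits of a split torus, in signature $(3,1)$. No result of these two papers is assumed.
\end{remarks}

\section{Notation and organization of the paper}

Implied constants may depend on $E$ and $K$. The integer $c$ is always large, $o(1)$ refers to $c\to\infty$, and
\[
\cL=\log c/\log\log c .
\]
We write $\e(x)=\exp(2\pi ix)$, $\tau$ for the number of divisors, $\omega$ for the number of prime divisors, and $\Avg$ for the average over a finite set. The letters $\ell,q$ denote rational primes. We will often use that
\begin{equation}\label{eq:primes}
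\sum_{\ell\mid n}\ell^{-a}\ll_a(\log c)^{1-a}\qquad(0<a<1,\ n\le c^2).
\end{equation}

Let $\pi$ be the base change to $K$ of the automorphic representation attached to $E$. Since $(N_E,D)=1$, the curve has no complex multiplication by $K$, so $\pi$ is a cuspidal representation of $\PGL_2(\mathbb A_K)$. Its coefficients $\lambda(\fn)$ are real and $|\lambda(\fn)|\leq\tau(\fn)$. Put $\cC=\Pic(\cO_c)$ and $h=|\cC|\ll c\log\log c$. For a primitive character $\psi$ of $\cC$ let
\[
L(s,\psi)=\sum_{(\fn,c)=1}\lambda(\fn)\psi(\fn)\N\fn^{-s}=L(E/K,\psi,s+\tfrac12).
\]
We need two facts about these functions.
\begin{enumerate}
\item[(F1)] With $Q_c=N_E|D|c^2/4\pi^2$, the function $Q_c^s\,\Gamma(1+s)^2L(\frac12+s,\psi)$ is entire, and it is even or odd according as $r=0$ or $r=1$.
\item[(F2)] We have $L^{(r)}(\frac12,\psi)\geq0$. If this number vanishes for $\psi$, then it vanishes for all Galois conjugates of $\psi$.
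\end{enumerate}
The second follows from the formulas of Waldspurger and Gross--Zagier in the form \cite[Theorems 1.2 and 1.5]{CST}. They express $L^{(r)}(\frac12,\psi)$ as a positive multiple of $\|\sum_{\sigma\in\cC}\psi(\sigma)P_\sigma\|^2$, where the $P_\sigma$ do not depend on $\psi$ and lie in a rational vector space whose complexification carries a positive definite Hermitian form.

For a function $\phi(\psi)=\sum_{\sigma\in\cC}\hat\phi(\sigma)\psi(\sigma)$ on the dual group $\widehat\cC$ we set
\[
[\phi]_1=\sum_\sigma|\hat\phi(\sigma)|,\qquad[\phi]_\infty=\max_\sigma|\hat\phi(\sigma)|.
\]
Then $|\phi|\le[\phi]_1$, $[\phi\phi']_1\le[\phi]_1[\phi']_1$ and $[\phi\phi']_\infty\le[\phi]_1[\phi']_\infty$. For a subgroup $H<\widehat\cC$ with annihilator $H^\perp<\cC$ we have
\begin{equation}\label{eq:poisson}
\sum_{\psi\in H}\phi(\psi)=\frac h{|H^\perp|}\sum_{\sigma\in H^\perp}\hat\phi(\sigma).
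\end{equation}

An integral ideal is \emph{primitive} if no rational integer greater than $1$ divides it. We note that
\begin{equation}\label{eq:distinct}
\begin{gathered}
\text{distinct primitive ideals prime to $c$ of norm at most $c^{1/2}$}\\
\text{have distinct classes in $\cC$.}
\end{gathered}
\end{equation}
Indeed, if $\fa,\fa'$ have the same class, then $\fa\overline{\fa'}=z\cO$ with $z\in\cO_c$ and $|z|^2\le c$, which forces $z\in\Z$.

The paper is arranged as a sequence of reductions. In \S\ref{sec:moment} we state a bound for sums of $\lambda$ over lattices and deduce a formula for the central values. In \S\ref{sec:galois} we average this formula over a Galois orbit and obtain Theorem~\ref{thm:main} and Corollary~\ref{cor:prime}. In \S\ref{sec:horo} we reduce the bound for lattice sums to an equidistribution theorem, which is proved in \S\ref{sec:equi}.

\section{Central values and sums over lattices}\label{sec:moment}

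Fix a smooth real function $W$ supported in $[\frac12,2]$ with $W(x)=W(1/x)$ and $\int W(x)\frac{dx}x=1$. Its Mellin transform $\widetilde W$ is even and $\widetilde W(0)=1$. Let $\fb$ run through a fixed set of integral representatives of the ideal classes of $K$. We consider the lattices
\begin{equation}\label{eq:lattice}
\Lambda=\Lambda_{\fb,b}=\Z b+c\fb,\qquad b\in\fb,\quad(b\fb^{-1},c)=1 .
\end{equation}
Such a lattice has index $c$ in $\fb$. We denote by $z_1,z_2$ a reduced basis, so that $z_1$ is a shortest vector and $|z_1||z_2|\asymp c$. For $\Sigma\subset\fb$ and $X>0$ put
\[
S(\Sigma,X)=\sum_{0\neq z\in\Sigma}\frac{\lambda(z\fb^{-1})}{\N(z\fb^{-1})^{1/2}}\,W\Bigl(\frac{\N(z\fb^{-1})}X\Bigr).
\]
At the critical length $X=c^2$ the trivial bound for $S(\Lambda,X)$ is $c^{o(1)}$. The following improvement is proved in \S\S\ref{sec:horo}--\ref{sec:equi}.

\begin{prop}\label{prop:lattice}
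There are $\eta,\kappa_0>0$ such that for all lattices \eqref{eq:lattice} and all $X\le c^{2+\eta}$ we have
$S(\Lambda\setminus\Z z_1,X)\ll\exp(-\kappa_0\cL)$.
\end{prop}

\subsection{The diagonal terms}
Ring class characters are trivial on rational integers, so we group together the ideals $t\fa$ with $t\geq 1$ an integer and $\fa$ primitive. For $\fa$ prime to $c$ let
\[
Z_\fa(s)=\sum_{(t,c)=1}\frac{\lambda(t\fa)}{\N(t\fa)^{1/2+s}},\qquad
Z(s)=Z_\cO(s)=\prod_{\ell\nmid c}Z_\ell(s),\qquad\nu_s(\fa)=\frac{Z_\fa(s)}{Z(s)} .
\]
The function $\nu_s$ is multiplicative, and each of its values is a finite product of quotients of Euler factors. For $\ell\nmid DN_E$, the number $\lambda(\ell\cO)$ is the sum of $\chi_K(\ell)$ and the $\ell$-th coefficient of $L(s,\Sym^2E)$, in the unitary normalization. Hence
\begin{equation}\label{eq:asai}
Z_\fa(s)=L(1+2s,\Sym^2E)\,L(1+2s,\chi_K)\,\N\fa^{-1/2-s}B_\fa(s),
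\end{equation}
where the Euler product $B_\fa$ converges absolutely for $\Re s\geq-\frac15$ and is $O_\epsilon((c\N\fa)^\epsilon)$ there. The two $L$-functions in \eqref{eq:asai} are entire and do not vanish at $1$.

Let $\theta>0$ be a small constant, to be chosen in \S\ref{sec:galois}. Implied constants will not depend on $\theta$, but $c$ is large in terms of $\theta$. Put $Y=(\theta\log c)^2$. We call an ideal \emph{smooth} if it lies above rational primes $\ell\le Y$ only, and \emph{rough} if it lies above primes $\ell>Y$ only. With both sums running over primitive ideals prime to $c$, define
\begin{gather*}
\cP_s(\psi)=\sum_{\fa\text{ smooth}}\nu_s(\fa)\psi(\fa),\qquad
\cR_s(\psi)=\sum_{\fa\text{ rough},\ \N\fa\le c^{1/8}}\nu_s(\fa)\psi(\fa),\\
F(s)=2Q_c^s\,\Gamma(1+s)^2\,\widetilde W(s)Z(s).
\end{gather*}

\begin{lem}\label{lem:local}
For $|s|\leq1/\log c$ the following hold.
\begin{enumerate}
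\item $\nu_s(\fp^k)\ll(k+1)\N\fp^{-k/2+k/\log c}$ for every primitive prime power $\fp^k$ prime to $c$.
\item $|F(0)|=(\log c)^{o(1)}$, $F(s)\ll|F(0)|$ and $F'(0)=(2+o(1))F(0)\log c$.
\item $[\cP_s]_1$ and $[1/\cP_0]_1$ are at most $\exp(O(\theta\cL))$, and $[\cP_s/\cP_0-1]_1\ll\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $\ell=\fp\bar\fp$ splits. As a function of $\psi(\fp)=\psi(\bar\fp)^{-1}$ on the unit circle, the Euler factor of $L(\frac12,\psi)$ at $\ell$ is the product of two complex conjugate numbers, so it is at least $(1+\ell^{-1/2})^{-4}$. Its mean over the circle is $Z_\ell(0)$. For inert $\ell$ the number $Z_\ell(0)$ is the Euler factor itself, and for ramified $\ell$ it is the mean over $\psi(\fp)=\pm1$. These factors are positive and obey the same lower bound. Since $Z_\ell'(s)\ll\ell^{-1+2/\log c}\log\ell$, we get $|Z_\ell(s)|\asymp1$, and (1) follows. By \eqref{eq:asai}, $Z(s)$ is a fixed function, holomorphic and non-zero at $0$, divided by $\prod_{\ell\mid c}Z_\ell(s)$. Thus $|\log|Z(0)||\ll\log\log\log c$ and $Z'(s)/Z(s)\ll\log\log c$, which gives (2).

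Finally $\cP_s=\prod_{\ell\le Y,\,\ell\nmid c}\cP_{s,\ell}$, where $Z_\ell(s)\cP_{s,\ell}(\psi)$ is the Euler factor of $L(\frac12+s,\psi)$ at $\ell$. Hence $[\cP_{s,\ell}]_1$ and $[1/\cP_{0,\ell}]_1$ are $1+O(\ell^{-1/2})$, and $[\cP_{s,\ell}-\cP_{0,\ell}]_1\ll|s|\ell^{-1/2}\log\ell$. Now (3) follows from $\sum_{\ell\le Y}\ell^{-1/2}\ll\theta\cL$ and $\sum_{\ell\le Y}\ell^{-1/2}\log\ell\ll\theta\log c$.
\end{proof}

\subsection{A formula for the central values}
The next proposition evaluates the first moment with an arbitrary twist. We state it as an identity whose error term has small Fourier coefficients.

\begin{prop}\label{prop:moment}
Let $\cM(\psi)=\Res_{s=0}s^{-r-1}F(s)\cP_s(\psi)\cR_s(\psi)$. There are $\kappa_1>0$, independent of $\theta$, and a function $\cE$ on $\widehat\cC$ with $[\cE]_\infty\le\exp(-\kappa_1\cL)$ such that
\[
L^{(r)}(\tfrac12,\psi)=\cM(\psi)+\cE(\psi)\qquad\text{for all primitive }\psi .
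\]
\end{prop}

\begin{proof}
By (F1) and a contour shift,
\[
L^{(r)}(\tfrac12,\psi)=\frac2{2\pi i}\int_{(2)}Q_c^s\,\Gamma(1+s)^2L(\tfrac12+s,\psi)\widetilde W(s)\frac{ds}{s^{r+1}}
=\sum_{(\fn,c)=1}\psi(\fn)w(\fn),
\]
where
\begin{gather*}
w(\fn)=\frac{2\lambda(\fn)}{\N\fn^{1/2}}\int_0^\infty W\Bigl(\frac{\N\fn}X\Bigr)V\Bigl(\frac X{Q_c}\Bigr)\frac{dX}X,\\
V(x)=\frac1{2\pi i}\int_{(2)}\Gamma(1+s)^2x^{-s}\frac{ds}{s^{r+1}}\ll_B\frac{1+|\log x|}{(1+x)^{B}}.
\end{gather*}
Write an integral ideal as $\fn=t\fa_1\fa_2$ with $\fa_1$ smooth, $\fa_2$ rough and both primitive. We call $\fn$ \emph{diagonal} if $\N\fa_1,\N\fa_2\le c^{1/8}$.

We claim that the non-diagonal ideals contribute
\begin{equation}\label{eq:offdiag}
\frac1{|\cO^\times|}\sum_{\fb}\sum_b\psi(b\fb^{-1})
\sum_{\substack{0\ne z\in\Lambda_{\fb,b}\\ z\fb^{-1}\text{ not diagonal}}}w(z\fb^{-1}),
\end{equation}
where $b$ runs over the generators of the $\cO$-module $\fb/c\fb$ modulo $(\Z/c\Z)^\times$. Indeed, if $z\fb^{-1}$ is prime to $c$, then $z$ lies in exactly one $\Lambda_{\fb,b}$, and $\psi(z\fb^{-1})=\psi(b\fb^{-1})$. If $z$ lies in some $\Lambda_{\fb,b}$ and $z\fb^{-1}$ is not prime to $c$, then $z\in\ell\fb$ for some $\ell\mid c$. The set of $b$ with $z\in\Lambda_{\fb,b}$ is then stable under the units of $\cO/c\cO$ that are congruent to $1$ modulo $c/\ell$. As $\psi$ is primitive, such $z$ cancel.

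We regard \eqref{eq:offdiag} as a function on all of $\widehat\cC$. Every class occurs $O(1)$ times in it, so its norm $[\,\cdot\,]_\infty$ is controlled by the inner sums. A line $\Z z\subset\Lambda$ contributes at most $c^{o(1)}/|z|$. The diagonal elements of $\Lambda$ fill $O(c^{1/4})$ lines, and those other than $\Z z_1$ have $|z|\gg c^{1/2}$. If $\Z z_1$ is not diagonal, then $|z_1|\gg c^{1/16}$. So up to $O(c^{-1/17})$ the inner sum is the sum of $w(z\fb^{-1})$ over $\Lambda\setminus\Z z_1$. The range $X>c^{2+\eta}$ is negligible, and Proposition~\ref{prop:lattice} bounds the rest by $O(\exp(-\kappa_0\cL)\log^2c)$.

For the diagonal ideals we sum over $t$ first and move the contour to $\Re s=-\frac15$. With $\fa=\fa_1\fa_2$, \eqref{eq:asai} gives
\[
\sum_{(t,c)=1}w(t\fa)=\Res_{s=0}\,s^{-r-1}F(s)\nu_s(\fa_1)\nu_s(\fa_2)+O(c^{-2/5+o(1)}).
\]
The errors are negligible as there are $O(c^{1/4})$ ideals $\fa$. It remains to remove the condition $\N\fa_1\le c^{1/8}$. Write the residue as an integral over $|s|=1/\log c$. Rankin's trick with exponent $1/\log Y$ shows that for small $\theta$
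\[
\sum_{\N\fa_1>c^{1/8}}|\nu_s(\fa_1)|\le c^{-1/(8\log Y)}\prod_{\ell\le Y}\bigl(1+O(\ell^{-1/2})\bigr)\le\exp(-\cL/20).
\]
Since $[\cR_s]_\infty\ll1$ by \eqref{eq:distinct}, the proposition follows with $\kappa_1=\min(\kappa_0/2,1/30)$.
\end{proof}

\section{Galois orbits}\label{sec:galois}

Put $\kappa=\theta^2/100$ and let $\chi$ be a primitive character of order $n\geq c\exp(-\kappa\cL)$. Its kernel has order $m=h/n\le\exp(2\kappa\cL)$. By genus theory the $2$-rank of $\cC$ is at least $\omega(c)-2$, while $\cC/\ker\chi$ is cyclic. Therefore
\begin{equation}\label{eq:omega}
2^{\omega(c)}\ll m\le\exp(2\kappa\cL).
\end{equation}
In this section $d$ denotes a squarefree divisor of $n$, and $H_d$ is the group generated by $\chi^d$, so that $|H_d^\perp|=md$. The Galois orbit $\cG=\{\chi^k:(k,n)=1\}$ consists of primitive characters and has indicator function $\sum_d\mu(d)\one_{H_d}$.

As in \cite{Chi}, the kernel of $\chi$ may contain ideals of small norm, and a mollifier is needed. Ours is $1/\cP_0$. It removes the smooth ideals, and the next lemma shows that no subgroup of moderate size contains many rough ones.

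\subsection{The main term}

\begin{lem}\label{lem:rough}
Let $|s|\le1/\log c$, and let $\Sigma$ be the sum of $|\nu_s(\fa)|$ over the ideals $\fa\neq\cO$ that occur in $\cR_s$ and lie in a given coset of a subgroup of $\cC$ of order $I$. Then $\Sigma\ll I^{3/5}$. If $\log I\le\theta^2\cL$, then $\Sigma\ll\theta/\log\log c$.
\end{lem}

\begin{proof}
By \eqref{eq:distinct} the sum has at most $I$ terms. Each is $O(\N\fa^{-2/5})$ and there are $O(x)$ ideals of norm at most $x$. This gives the first bound.

For the second, let $\mathcal S_k$, $k\ge1$, be the set of ideals in the sum with $Y^k\le\N\fa<Y^{k+1}$. They are products of at most $k$ split prime ideals, and $|\nu_s(\fa)|\le(C/\sqrt Y)^k$ for a constant $C$. Choose at random one prime ideal above each split prime. For some choice at least $2^{-k}|\mathcal S_k|$ elements of $\mathcal S_k$ involve only chosen primes, and all products of such elements are primitive.

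Put $j=\lceil\theta^2\cL/k\rceil$. The products of $j$ such elements lie in a single coset. They have norm at most $c^{1/2}$: this is clear if $j=1$, and otherwise the norm is at most $Y^{2kj}\le c^{8\theta^2}$. So by \eqref{eq:distinct} there are at most $I$ different products. Each has at most $jk$ prime factors, and hence arises at most $j^{jk}$ times. It follows that
\[
|\mathcal S_k|\le(2j)^kI^{1/j}\le(12\,\theta^2\cL)^k .
\]
Thus $\Sigma\le\sum_{k\geq1}(12C\theta/\log\log c)^k$.
\end{proof}

\begin{lem}\label{lem:mainterm}
If $\theta$ is small enough, then $\bigl|\sum_{\psi\in\cG}\cM(\psi)/\cP_0(\psi)\bigr|\geq h\exp(-3\kappa\cL)$.
\end{lem}

\begin{proof}
If $\chi(\sigma)$ has order $k$, then the average of $\psi(\sigma)$ over $\cG$ is $\mu(k)/\varphi(k)$. Its absolute value is therefore at most $\sum_d\varphi(d)^{-1}\one_{H_d^\perp}(\sigma)$. We apply Lemma~\ref{lem:rough} to cosets of $H_d^\perp$, using the second bound when $d\le d_0=\exp(\theta^2\cL/2)$ and the first otherwise. For every $\sigma\in\cC$ and $|s|\le 1/\log c$ this gives
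\[
\Avg_{\psi\in\cG}\psi(\sigma)\bigl(\cR_s(\psi)-1\bigr)\ll\frac\theta{\log\log c}\sum_d\frac1{\varphi(d)}+m\sum_{d>d_0}d^{-1/3}\ll\theta .
\]
Here we used that $\sum_d1/\varphi(d)=n/\varphi(n)\ll\log\log c$, and that the second term is at most $md_0^{-1/6}\exp(o(\cL))=o(1)$ by \eqref{eq:primes}.

Together with Lemma~\ref{lem:local}(3) this shows that the average of $\cP_s\cR_s/\cP_0$ over $\cG$ is $1+O(\theta)$ on the disc $|s|\le1/\log c$. Its derivative at $0$ is therefore $O(\theta\log c)$. By Lemma~\ref{lem:local}(2),
\[
\Avg_{\psi\in\cG}\cM(\psi)/\cP_0(\psi)=F(0)(2\log c)^r(1+O(\theta)).
\]
As $|\cG|\gg h/(m\log\log c)$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
The number of divisors $d$ may be larger than the saving in Proposition~\ref{prop:moment}. We truncate the sum over $d$ using positivity.

Let $\one_*$ be the indicator function of the primitive characters, and let $L_*=\one_*(\cM+\cE)$. By Proposition~\ref{prop:moment} and (F2) we have $L_*\geq0$. By M\"obius inversion, $\one_*$ is a signed sum of $2^{\omega(c)}$ indicator functions of subgroups. Each of these meets $H_d$ in a subgroup of index $I\ge d$ in $\widehat\cC$. So \eqref{eq:poisson}, \eqref{eq:omega}, Lemma~\ref{lem:local} and the first bound of Lemma~\ref{lem:rough} give, for $\phi=1$ and for $\phi=1/\cP_0$,
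\begin{equation}\label{eq:twobounds}
\begin{aligned}
\Bigl|\sum_{H_d}\one_*\cE\phi\Bigr|&\le h\exp\bigl((O(\theta)-\kappa_1)\cL\bigr),\\
\Bigl|\sum_{H_d}\one_*\cM\phi\Bigr|&\le h\,d^{-1/3}\exp(O(\theta\cL)).
\end{aligned}
\end{equation}
Let $k=\lfloor\kappa_1\cL/(4\log\log c)\rfloor$. There are at most $(\log c)^{k+1}\le\exp(\kappa_1\cL/3)$ divisors $d$ with $\omega(d)\le k+1$, and by \eqref{eq:primes}
\[
\sum_{\omega(d)>k}d^{-1/3}\le\sum_{j>k}\frac{O((\log c)^{2/3})^j}{j!}\le\sum_{j>k}(\log c)^{-j/4}\le\exp(-\kappa_1\cL/20).
\]
Bonferroni's inequality and $L_*\geq 0$ give
\[
\Bigl|\sum_{\cG}\frac{L_*}{\cP_0}-\sum_{\omega(d)\le k}\mu(d)\sum_{H_d}\frac{L_*}{\cP_0}\Bigr|
\le[1/\cP_0]_1\sum_{\omega(d)=k+1}\sum_{H_d}L_* .
\]
We use \eqref{eq:twobounds} to bound the right hand side, to discard $\cE$ from the truncated sum, and then to extend that sum to all $d$. The result is
\[
\Bigl|\sum_{\cG}\frac{L_*}{\cP_0}-\sum_\cG\frac{\cM}{\cP_0}\Bigr|\le h\exp\bigl((O(\theta)-\kappa_1/20)\cL\bigr).
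\]
For small $\theta$ this is less than the lower bound in Lemma~\ref{lem:mainterm}. Hence $L^{(r)}(\frac12,\psi)\neq0$ for some $\psi\in\cG$, and by (F2) also for $\psi=\chi$. \qed

\subsection{Proof of Corollary \ref{cor:prime}}
Let $c=p$. Then $h\asymp p$ and $\cC$ has a cyclic subgroup of bounded index, so for $k\mid h$ the subgroup of $k$-th powers has index $O(k)$. The imprimitive characters have bounded order. By Theorem~\ref{thm:main}, a character that violates \eqref{eq:minimal} therefore has order $k\le p\exp(-\kappa\cL)$. The number of characters of such order is
\[
\ll\sum_{k\mid h,\ k\le p\exp(-\kappa\cL)}k\ll p\exp(-\kappa\cL/2)\sum_{j\mid h}j^{-1/2}\ll p\exp(-\kappa\cL/3).
\]

If $E$ has no complex multiplication and $\chi$ satisfies \eqref{eq:minimal}, then the $\chi$-eigenspace of $E(K[p])\otimes\C$ has dimension $r$. For $r=1$ this is due to Bertolini--Darmon \cite{BD} and Nekov\'a\v r \cite{Nek1}, and for $r=0$ see \cite{Nek2}. The characters of order $k$ factor through a subfield of $K[p]$ of degree $O(k)$, which is tamely ramified at $p$. Adjoining $E[2]$ to it we get a field of degree $O(k)$ whose discriminant, and hence whose class number, is at most $p^{O(k)}$. A $2$-descent shows that $E$ has rank $O(k\log p)$ over this field. Summing over the same $k$ as above gives the corollary with $\kappa'=\kappa/4$. \qed

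\section{Horospheres in Bianchi manifolds}\label{sec:horo}

Let $G=\PGL_2(\C)$, equipped with the standard left invariant metric, and put $u(\beta)=\smat{1&\beta\\0&1}$ and $a(t)=\smat{t&0\\0&1}$. For an integer $n\geq1$ let $U(n)$ be the projective image of the group of matrices in $\GL_2(\widehat\cO)$ whose off-diagonal entries are divisible by $n$, and let $\Gamma_n=\PGL_2(K)\cap U(n)$. If a bounded function $\Psi$ on $G$ is left invariant under a lattice commensurable with $\Gamma_1$, we denote its mean by $\mean\Psi$ and put $\|\Psi\|_k=\mean{|\Psi|^k}^{1/k}$. The mean does not change under left translation by $\PGL_2(K)$ or right translation by $G$.

For a lattice \eqref{eq:lattice} let $\Lambda^*=\{\beta\in K:\Tr(\beta\Lambda)\subset\Z\}$. It contains $\cO$ with index $c|D|\N\fb$.

\begin{thm}\label{thm:equi}
Let $J\geq1$ be a multiple of $2D\N\fb$, let $\Phi$ be a bounded real Lipschitz function on $\Gamma_J\backslash G$ with $\mean\Phi=0$, and let $0<\eta\le\frac1{32}$. There is $\kappa_2=\kappa_2(\eta)>0$ such that if $|z_1|\geq c^\eta$ and $c^{-1.1}\le y\le c^{-0.9}$, then
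\[
\Avg_{\beta\in\Lambda^*/J\cO}\Phi\bigl(u(\beta)a(y)\bigr)\ll_{\Phi,J,\eta}\exp(-\kappa_2\cL).
\]
\end{thm}

Lattices with a shorter vector will be treated one line at a time, by means of the following standard estimate. We include its proof because we need the dependence on the level.

\begin{lem}\label{lem:horocycle}
Let $f$ be a smooth function on $\PSL_2(\R)$ that is left invariant under the principal congruence subgroup of level $M$. Suppose that its left invariant derivatives of order at most $2$, including $f$ itself, are $O(1)$. Then for every integer $n\neq0$ and $0<y<\frac12$,
\[
\frac1M\int_0^Mf(u(x)a(y))\,\e(-nx)\,dx\ll M^{O(1)}\tau(|n|)\,y^{1/5}.
\]
\end{lem}

\begin{proof}
Choose a smooth left $u(\Z)$-invariant function $\rho$ with bounded derivatives, supported on $\Im(g.i)\geq\frac12$, whose translates by $u(\Z)\backslash\PSL_2(\Z)$ sum to $1$. Then $f(g)=\sum_\gamma f_\gamma(\gamma g)$, where $f_\gamma(g)=\rho(g)f(\gamma^{-1}g)$ depends only on $\gamma$ modulo $M$. Expand $f_\gamma=\sum_{j\in\Z}f_{\gamma,j}$ with $f_{\gamma,j}(u(x)g)=\e(jx/M)f_{\gamma,j}(g)$. These functions are supported on $\Im(g.i)\geq\frac12$ and are $O(\min(1,M^2/j^2))$.

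Only the matrices $\gamma=\smat{a&*\\k&d}$ with $k\geq1$ contribute, and for them $\gamma=u(a/k)w_ku(d/k)$ with $w_k=\smat{0&-1/k\\k&0}$. After unfolding, our integral becomes
\[
\frac1{M^2}\sum_{\gamma_0\bmod M}\sum_j\sum_{k\ge1}\ \sum_{\substack{a,d\bmod kM\\\gamma\equiv\gamma_0\bmod M}}\e\Bigl(\frac{ja+nMd}{kM}\Bigr)\int_\R f_{\gamma_0,j}(w_ku(x)a(y))\,\e(-nx)\,dx .
\]
The last integrand vanishes unless $k\ll y^{-1/2}$ and $x\ll\sqrt y/k$. Write $k=k'k''$ with $k'\mid M^\infty$ and $(k'',M)=1$. The sum over $a,d$ is the product of a sum of at most $k'M^2$ roots of unity and a Kloosterman sum modulo $k''$. By Weil's bound the total is
\[
\ll M^{O(1)}\sqrt y\sum_{k\ll y^{-1/2}}\tau(k'')\,(n,k'')^{1/2}(k'')^{-1/2}\ll M^{O(1)}\tau(|n|)\,y^{1/5}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lattice}, assuming Theorem \ref{thm:equi}]
There are $O(X/c)$ points of $\Lambda\setminus\Z z_1$ with $|z|\ll\sqrt X$, so the divisor bound suffices for $X\le c^{2-\eta}$. Assume that $c^{2-\eta}\le X\le c^{2+\eta}$ and put $y=X^{-1/2}$.

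The Kirillov model of $\pi_\infty$ contains $C_c^\infty(\C^\times)$, see \cite{Jac}. Take the smooth vector of $\pi$ whose Kirillov function at infinity is $t\mapsto W(|t|^2/\N\fb)$ and whose finite part is the translate of the new vector by the diagonal idele corresponding to $(\fb\sqrt D)^{-1}$. Its restriction $\Phi$ to $G$ has the Fourier expansion
\begin{equation}\label{eq:fourier}
\Phi(u(\beta)a(y))=\sum_{0\ne z\in\fb}\frac{\lambda(z\fb^{-1})}{\N(z\fb^{-1})^{1/2}}\,W\bigl(\N(z\fb^{-1})y^2\bigr)\,\e(\Tr z\beta).
\end{equation}
The function $\Phi$ is $\Gamma_J$-invariant for a suitable fixed $J$. Being cuspidal, it has mean zero and all its derivatives are bounded. The right hand side of \eqref{eq:fourier} is real, so we may replace $\Phi$ by its real part.

Suppose that $|z_1|\geq c^\eta$. By \eqref{eq:fourier} the average in Theorem~\ref{thm:equi} is $S(\Lambda,X)$. Since trivially $S(\Z z_1,X)\ll c^{-\eta/2}$, we are done in this case.

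Suppose that $|z_1|<c^\eta$. The relevant points lie on $O(c^{2\eta})$ lines $z_0+\Z z_1$ with $z_0=jz_2$ and $0\neq j\ll c^{2\eta}$. Put $v=\bar z_1/\sqrt D$. The form $z\mapsto\Tr(zv)$ is integral on $\cO$ and has kernel $\R z_1$. So $z\in z_0+\Z z_1$ if and only if $z\equiv z_0\bmod z_1\cO$ and $\Tr(zv)=n$, where $n=\Tr(z_0v)$ satisfies $0\neq n\ll c^2$. Detecting both conditions by characters we find that
\[
|S(z_0+\Z z_1,X)|\le\max_{\beta_0\in(z_1\sqrt D)^{-1}\cO}\Bigl|\int_0^1\Phi\bigl(u(\beta_0+xv)a(y)\bigr)\e(-nx)\,dx\Bigr| .
\]
The integrand has period $1$, and $\Phi(u(\beta_0+xv)a(y))=f(u(x)a(y/|v|))$ for
\[
f(g)=\Phi\bigl(u(\beta_0)a(v)\,g\,a(|v|/v)\bigr).
\]
This function satisfies the hypotheses of Lemma~\ref{lem:horocycle} with $M=J|D|^3|z_1|^6$. Hence $S(\Lambda\setminus\Z z_1,X)\ll c^{O(\eta)-1/6}$, which suffices once $\eta$ is fixed small enough.
\end{proof}

\section{Large deviations and nearby pairs}\label{sec:equi}

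It remains to prove Theorem~\ref{thm:equi}. Implied constants may now depend on $\Phi$, $J$ and $\eta$. We assume that $|\Phi|\le1$ and put
\[
\alpha=\eta/4,\qquad\delta=\alpha/6,\qquad A=|z_1|^2\geq c^{8\alpha}.
\]
For a positive rational number $t$ let $(t.\Psi)(g)=\Psi(a(t)ga(t)^{-1})$. The finite group $\Lambda^*/J\cO$ is permuted by every integer prime to $Jc$, and this will allow us to replace $\Phi$ by an average $\Psi$ of functions $t.\Phi$. In \S\ref{sub:ld} we construct such an average that is small outside a set of very small measure. In \S\ref{sub:pairs} we show that our points are well separated. In \S\ref{sub:end} we conclude that few of them lie in the exceptional set.

\subsection{Large deviations}\label{sub:ld}
Put $P=(\log c)^{1/\delta}$.

\begin{lem}\label{lem:hecke}
Let $n\le c$. Let $t$ run over the quotients $q/q'$ of distinct primes in $[P,2P]$ that split in $K$ and do not divide $nJcA$. Let $f_1,f_2$ be real functions on $\Gamma_n\backslash G$ bounded by $1$, with $f_1$ having Lipschitz constant at most $c$. Then for $0<x<1$
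\[
\Avg_t\bigl|\mean{(t.f_1)(t^{-1}.f_2)}-\mean{f_1}\mean{f_2}\bigr|
\ll(P^{-4+2\delta})^{2\min(x,1-x)}\|f_1\|_{\frac1x}\|f_2\|_{\frac1{1-x}}+c^{-2}.
\]
\end{lem}

\begin{proof}
Regard $\Gamma_n\backslash G$ as a connected component of $\PGL_2(K)\backslash\PGL_2(\mathbb A_K)/U(n)$ and extend functions by zero. By strong approximation,
\[
\mean{(t.f_1)(t^{-1}.f_2)}=\mean{(t^2.f_1)f_2}=\mean{(T_tf_1)f_2},
\]
where $T_t$ is the right translation by $a(t^{-2})\in G$ composed with the averages over the spheres of radius $2$ in the trees at the four primes above $qq'$. Let $\mathcal S$ be the right convolution with a standard smooth probability density supported in the ball of radius $c^{-3}$. Replacing $f_1$ by $\mathcal Sf_1$ costs $O(c^{-2})$. It is therefore enough to bound, for arbitrary signs $\epsilon_t$, the norm on $L^{1/x}$ of the operator
\[
f\mapsto\Avg_t\epsilon_t\bigl(T_t\mathcal Sf-\mean f\bigr).
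\]
Its norm on $L^1$ and on $L^\infty$ is at most $2$. By the Riesz--Thorin theorem it suffices to show that its norm on $L^2$ is $O(P^{-4}\log^2c)$.

The operator kills constants. A function of mean zero is orthogonal to all one-dimensional automorphic representations, so we need only consider cuspidal and unitary Eisenstein representations $\sigma$ with a $U(n)$-fixed vector. On $\sigma$ the spherical average at a prime $\fq$ above $q$ acts by the scalar $(q\lambda_\sigma(\fq^2)-1)/(q^2+q)$. There are $\gg P/\log P$ admissible primes $q$, and we have
\begin{equation}\label{eq:RS}
\Avg_q\sum_{\fq\mid q}|\lambda_\sigma(\fq^2)|^2\ll\log\bigl(P\,C(\sigma)\bigr),
\end{equation}
where $C(\sigma)$ is the analytic conductor. This is trivial for Eisenstein or dihedral $\sigma$. Otherwise $\Pi=\Sym^2\sigma$ is cuspidal on $\GL_3$ by \cite{GJ}, with $\lambda_\Pi(\fq)=\lambda_\sigma(\fq^2)$ and $\log C(\Pi)\ll\log C(\sigma)$. Then \eqref{eq:RS} is the case $\epsilon=1/\log P$ of the bound
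\[
\sum_{\fq\text{ unramified}}\frac{|\lambda_\Pi(\fq)|^2\log\N\fq}{\N\fq^{1+\epsilon}}\ll\frac1\epsilon+\log C(\Pi)\qquad(0<\epsilon\le1),
\]
which follows from the Hadamard factorization of $L(s,\Pi\times\tilde\Pi)$, see \cite{ST,BTZ}.

Thus $\Avg_t\epsilon_tT_t$ has norm $O(P^{-4}\log^2(P\,C(\sigma)))$ on $\sigma$. If $\Omega_\sigma$ is the eigenvalue of the holomorphic Casimir operator, then $C(\sigma)\ll(c+|\Omega_\sigma|)^{O(1)}$. Integration by parts shows that $\mathcal S$ has norm $O(\min(1,c^6/|\Omega_\sigma|))$ on $\sigma$. The product of the two bounds is $O(P^{-4}\log^2c)$, as required.
\end{proof}

\begin{prop}\label{prop:ld}
There are a squarefree integer $R$ prime to $JcA$ with $R^2=c^{1-\alpha+o(1)}$, and an average $\Psi$ of functions $(d_1/d_2).\Phi$ with $d_1d_2=R$, with the following properties. The function $\Psi$ is $\Gamma_{JR}$-invariant and has Lipschitz constant at most $c^{o(1)}$. For some $\kappa_2=\kappa_2(\eta)>0$, the set where $|\Psi|>\exp(-\kappa_2\cL)$ has probability at most $R^{-2}c^{3\delta+o(1)}$.
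\end{prop}

\begin{proof}
Let $j_0$ be maximal with $P^{4j_0}\le c^{1-\alpha}$, so that $j_0\asymp\cL$. Let $k_0$ and $k_1$ be the least even integers exceeding $\delta^{-2}$ and $100\delta^{-2}\log P$ respectively, and put
\[
\rho=P^{(-4+11\delta)/k_1}\geq\exp(-\delta^2/25).
\]
Starting from $\Psi_0=\Phi$ we will choose $t_j=q_j/q_j'$ and set
\[
\Psi_j=\tfrac12\bigl(t_j.\Psi_{j-1}+t_j^{-1}.\Psi_{j-1}\bigr)\qquad(1\le j\le j_0).
\]
Then $\Psi_j$ has mean zero, is bounded by $1$, has Lipschitz constant $O(2^j)$, and is invariant under $\Gamma_n$ for $n=Jq_1q_1'\cdots q_jq_j'$. We will take $\Psi=\Psi_{j_0}$ and $R=\prod_jq_jq_j'=P^{2j_0}c^{o(1)}$. Only the last assertion of the proposition needs proof.

Write $f=\Psi_{j-1}$. Apply Lemma~\ref{lem:hecke} to $f^i$ and $f^{k-i}$ with $x=i/k$, for all even $k\le k_1$ and all $i$ with $|i-k/2|\le\delta k$. There are at most $k_1^2=P^{o(1)}$ such pairs. By Markov's inequality we can choose $t=t_j$ so that for all of them
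\begin{equation}\label{eq:choice}
\bigl|\mean{(t.f)^i(t^{-1}.f)^{k-i}}-\mean{f^i}\mean{f^{k-i}}\bigr|\le\tfrac12P^{-4+11\delta}\|f\|_k^k+c^{-1}.
\end{equation}
For $k=2$ this gives $\|\Psi_j\|_2^2\le\frac23\|f\|_2^2+c^{-1}$. Hence $\|\Psi_j\|_2^2\le2(\frac23)^j$ and
\begin{equation}\label{eq:base}
\|\Psi_j\|_{k_0}\le\|\Psi_j\|_2^{2/k_0}\le2\rho^j .
\end{equation}

Now let $k_0<k\le k_1$ be even and expand $\mean{\Psi_j^k}$ by the binomial theorem. The terms with $|i-k/2|>\delta k$ have total weight at most $2\exp(-2\delta^2k)\le\frac12\rho^k$ by Hoeffding's inequality, and each is at most $\|f\|_k^k$ by H\"older's inequality. For the other terms we use \eqref{eq:choice}, noting that $i,k-i\le k-2$ and $P^{-4+11\delta}\le\rho^k$. We obtain
\[
\|\Psi_j\|_k^k\le\rho^k\|f\|_k^k+\|f\|_{k-2}^k+c^{-1}.
\]
Since $c^{-1/k}\le\rho^{j_0}$, it follows that $\|\Psi_j\|_k\le\rho\|\Psi_{j-1}\|_k+\|\Psi_{j-1}\|_{k-2}+\rho^{j}$. So the numbers $b_k=\max_{j\le j_0}\rho^{-j}\|\Psi_j\|_k$ satisfy $b_k\le1+j_0(2b_{k-2}+1)$. With \eqref{eq:base} this gives $b_{k_1}\le(4j_0)^{k_1}$. As $k_1\ll\log\log c$, we conclude that
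\[
\|\Psi\|_{k_1}^{k_1}\le c^{o(1)}P^{(-4+11\delta)j_0}.
\]
Therefore $|\Psi|>P^{-\delta j_0/k_1}$ has probability at most $c^{o(1)}P^{(-4+12\delta)j_0}\le R^{-2}c^{3\delta+o(1)}$. Finally $P^{-\delta j_0/k_1}\le\exp(-\delta^3j_0/101)\le\exp(-\kappa_2\cL)$ for a suitable $\kappa_2$.
\end{proof}

\subsection{Nearby pairs}\label{sub:pairs}
Fix $R$ as in Proposition~\ref{prop:ld}. Let $\fb^*=(\fb\sqrt D)^{-1}$ and choose $\xi\in\fb^*$ with $\xi b\sqrt D\equiv1\bmod c$. An element $x\in\cO$ satisfies $\Tr(x/\sqrt D)\equiv0\bmod c$ exactly when $x\in\Z+c\cO$. Hence $\Lambda^*=\Z\xi/c+\fb^*$ and $\Lambda^*/\fb^*\cong\Z/c\Z$. The element $\zeta=J\xi$ lies in $\cO$, and for $x\in\cO$
\begin{equation}\label{eq:zeta}
c\mid x\zeta\ \Longrightarrow\ c\mid Jx .
\end{equation}
For $\beta\in\Lambda^*$ define $t_\beta\in\Z/c\Z$ by $R\beta\in t_\beta\xi/c+\fb^*$, so that $JR\beta\in t_\beta\zeta/c+\cO$. Let $\cB$ be a set of representatives for those $\beta\in\Lambda^*/J\cO$ that have $(t_\beta,c)\le c^{1/10}$. This omits a proportion at most $\tau(c)c^{-1/10}$ of the classes. Put $x_\beta=u(R\beta)a(y)$.

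\begin{prop}\label{prop:pairs}
There are $O(c)$ triples $(\beta,\beta',\gamma)$ such that $\beta,\beta'\in\cB$, the matrix $\gamma\in\SL_2(\cO)$ is diagonal modulo $R$, and $\gamma x_\beta$ is within distance $1$ of $x_{\beta'}$.
\end{prop}

\begin{proof}
Write $\gamma=\smat{\gamma_1&\gamma_2\\\gamma_3&\gamma_4}$ and $g=u(-R\beta')\gamma u(R\beta)=\smat{g_1&g_2\\g_3&g_4}$. Then
\begin{gather*}
g_1=\gamma_1-R\beta'\gamma_3,\qquad g_3=\gamma_3,\qquad g_4=\gamma_4+R\beta\gamma_3,\\
g_2=\gamma_2+R\beta\gamma_1-R\beta'\gamma_4-R^2\beta\beta'\gamma_3 .
\end{gather*}
The distance condition gives $g_1,g_4\ll1$, $g_2\ll y$ and $g_3\ll1/y$. Moreover $Jcg_1,Jcg_4\in\cO$, both $g_3$ and $(Jc)^2g_2$ lie in $R\cO$, and
\begin{equation}\label{eq:g2}
(Jc)^2g_2\equiv-t_\beta t_{\beta'}\zeta^2\gamma_3\pmod{c\cO}.
\end{equation}

If $g_3=0$, then $\gamma_1,\gamma_4$ are units and $g_2\in R(Jc)^{-1}\cO$. The bound $g_2\ll c^{-0.9}$ forces $g_2=0$, so $\beta$ determines the triple up to $O(1)$ choices. This case contributes $O(c)$. If $g_2=0$ and $g_3\neq0$, then by \eqref{eq:g2} and \eqref{eq:zeta} the entry $\gamma_3$ is divisible by a divisor of $c$ of size $\gg c^{4/5}$. It is also divisible by $R$, which contradicts $\gamma_3\ll c^{1.1}$. From now on $g_2g_3\neq0$, and we put
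\[
v_1=g_1\bar g_4\ll1,\qquad v_2=\bar g_2g_3\ll1 .
\]
Let $f$ be the largest divisor of $c$ in $\Z$ that divides $\gamma_3$.

\begin{claim}\label{cl:mult}
Given $f$ and $v_2$, there are at most $fc^{o(1)}$ triples. Given $f$, there are at most $c^{1+2\alpha+o(1)}f^{-2}$ values of $v_2$.
\end{claim}

By the divisor bound, $v_2$ determines $g_2$ and $g_3$ up to $c^{o(1)}$ choices. The number $g_1g_4=1+g_2g_3$ is congruent to $1$ modulo $R$, hence non-zero, so the same holds for $g$. If $\beta$ and $\beta+\beta_0$ both occur with the same $g$, then $R\beta_0\gamma_3\in\cO$, so $c\mid Jt_{\beta_0}\gamma_3$. This leaves $O(f)$ choices for $\beta$. Finally $g$ and $\beta$ determine $R\beta'$, and hence $\beta'$, modulo $\cO$.

For the second statement, multiply \eqref{eq:g2} by $\bar\gamma_3$. We see that $(Jc/f)^2\bar v_2$ lies in the lattice $\Z\zeta^2+(c/f)\cO$, whose index in $\cO$ is at least $c/f$ and is prime to $R$. It also lies in $R^2\cO$. So $(Jc/fR)^2\bar v_2$ is a non-zero vector of this lattice, of length at most $\varrho=c^{1+\alpha+o(1)}f^{-2}$. There are $O(\varrho^2f/c+\varrho)$ such vectors, which proves Claim~\ref{cl:mult}.

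By Claim~\ref{cl:mult} the triples with $f>c^{3\alpha}$ number at most $c^{1-\alpha+o(1)}$. To handle the others it suffices to prove that
\begin{equation}\label{eq:goal}
v_2\text{ takes at most }c^{1-5\alpha+o(1)}\text{ values.}
\end{equation}
Let $\sG=(\Tr\bar z_iz_j)_{i,j}$ be the Gram matrix of $\Lambda$. Its first entry $2A$ and its determinant $\Delta=|D|(c\N\fb)^2$ are prime to $R$. Let $\sI=\smat{0&1\\-1&0}$. To a triple we attach the matrix $\sX=(x_{ij})$ with
\[
x_{ij}=\Tr(v_1\bar z_iz_j)+\Tr(v_2\bar z_i\bar z_j)\ll|z_i||z_j| .
\]
The map $(v_1,v_2)\mapsto\sX$ is a real linear isomorphism that sends $(i,0)$ to a multiple of $\sI$. So $v_2$ is determined by the symmetric part of $\sX$.

\begin{claim}\label{cl:X}
The matrix $\sX$ is integral, the integer $\mathcal D(\sX)=D\det\smat{\sG&\sX\\\sX^t&\sG}$ is a square, and for some $\lambda_0,\mu_0\in\Z$
\begin{equation}\label{eq:cong}
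\sX\equiv\lambda_0\sG+\mu_0\sI,\qquad\Delta\lambda_0^2+\mu_0^2\equiv\Delta\pmod{R^2}.
\end{equation}
\end{claim}

On Hermitian $2\times2$ matrices consider the bilinear form with $(H,H)=-2\det H$. It is invariant under $H\mapsto g^*Hg$ for $g\in\SL_2(\C)$. On the lattice of Hermitian matrices over $\cO$ it is integral, of determinant $D$. For $z\in\Lambda$ the matrix
\[
H_{z,\beta}=u(-R\beta)^*\smat{0&\bar z\\z&0}u(-R\beta)=\smat{0&\bar z\\z&-R\Tr z\beta}
\]
belongs to this lattice, and $(H_{z,\beta},H_{z',\beta})=\Tr\bar zz'$. The lower left entry of $g^*\smat{0&\bar z\\z&0}g$ is $v_1z+v_2\bar z$. Hence $x_{ij}=(H_{z_i,\beta},\gamma^*H_{z_j,\beta'}\gamma)$. So $\smat{\sG&\sX\\\sX^t&\sG}$ is the Gram matrix of four lattice vectors, which gives the first two assertions. At the primes dividing $R$ the numbers $v_1,v_2$ are integral, with $v_2\equiv0$ and $|v_1|^2=|1+g_2g_3|^2\equiv1$ modulo $R^2$. The matrix $(\Tr v_1\bar z_iz_j)_{i,j}$ has symmetric part $(\Re v_1)\sG$ and determinant $\Delta|v_1|^2$. This gives \eqref{eq:cong} and proves Claim~\ref{cl:X}.

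Call $x_{11}$ \emph{exceptional} if $4A^2-x_{11}^2=|D|w^2$ for some $w\in\Q$, possibly zero. Then $x_{11}+w\sqrt D$ is an element of $\cO$ of norm $4A^2$, so there are $c^{o(1)}$ exceptional values. The entry $x_{11}$ determines $\lambda_0$, and hence the symmetric part of $\sX$, modulo $R^2$. Since $x_{12}+x_{21}\ll c$ and $x_{22}\ll c^2/A$, the exceptional $x_{11}$ account for at most
\[
c^{o(1)}\frac c{R^2}\cdot\frac{c^2}{AR^2}\le c^{1-6\alpha+o(1)}
\]
values of $v_2$. It remains to count the matrices $\sX$ that come from triples and have $x_{11}$ not exceptional. We call them \emph{solutions}. We will show that they are sparse in the set $\mathcal X$ of all integral matrices that satisfy \eqref{eq:cong}, $x_{11}\neq\pm2A$ and $|x_{ij}|\le C|z_i||z_j|$, where $C$ is a large constant.

\begin{claim}\label{cl:size}
We have $|\mathcal X|\le c^{1+3\alpha+o(1)}$.
\end{claim}

Given $x_{11}$, let $R_\pm$ be the product of the primes $q\mid R$ with $q^2\mid x_{11}\mp2A$. These two numbers are coprime, and $R_+R_-\ll A$ because $x_{11}\ne\pm2A$. The congruence $\mu_0^2\equiv\Delta(1-\lambda_0^2)$ has $q$ roots modulo $q^2$ if $q\mid R_+R_-$, and at most two otherwise. Given $R_\pm$ there are $O(1+A(R_+R_-)^{-2})$ values of $x_{11}$. Summing over the $c^{o(1)}$ choices of $R_\pm$ we find at most $Ac^{o(1)}$ pairs $(x_{11},\mu_0\bmod R^2)$. Each pair leaves $O((c/R^2)^2\cdot c^2/(AR^2))$ choices for the other three entries. This proves Claim~\ref{cl:size}.

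Fix a residue class modulo $R$ that meets $\mathcal X$, that is, fix $\lambda_0,\mu_0$ modulo $R$. The integral matrices $\sY$ with
\begin{equation}\label{eq:tangent}
\sY\equiv kR(\mu_0\sG-\Delta\lambda_0\sI)\pmod{R^2}\quad\text{for some }k\in\Z
\end{equation}
form a lattice, and adding them preserves \eqref{eq:cong} within this class. The matrix in brackets has determinant congruent to $\Delta^2$ modulo $R$, so the lattice has index $R^7=o(c^{7/2})$. Put $T=c^{1/8}$. By Minkowski's theorem the lattice contains $\sY\neq0$ with $|y_{ij}|\le|z_i||z_j|/T$. We fix one such $\sY$ for each class.

\begin{claim}\label{cl:line}
If $\sX$ is a solution, then $\mathcal D(\sX+t\sY)$ is a square for only $O(T^{1/2}\log T)$ integers $|t|\le T$.
\end{claim}

Let $p(t)=\mathcal D(\sX+t\sY)$. This integral polynomial has degree at most $4$ and coefficients of size at most $c^{O(1)}$. Suppose first that it is not a constant multiple of a square. By Weil's bound, for all but $O(\log c)$ primes $\ell$ its value is a square modulo $\ell$ on at most $\ell/2+O(\sqrt\ell)$ residue classes. The large sieve \cite[Chapter 7]{IK}, applied with the primes $\ell\le\sqrt T$, then gives the claim.

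If $\det\sY\ne0$, then $p$ has the negative leading coefficient $D(\det\sY)^2$. So if $p$ is a constant multiple of a square, it is negative except at no more than two points, and the claim holds again.

If $\det\sY=0$, then $k^2\Delta^2\equiv0\bmod R$ in \eqref{eq:tangent}, and so $\sY\equiv0\bmod R^2$. The entries $y_{11},y_{12},y_{21}$ are $O(c^{7/8})$, so they vanish, and only $x_{22}$ varies with $t$. The Desnanot--Jacobi identity gives
\[
(4A^2-x_{11}^2)\det\smat{\sG&\sX\\\sX^t&\sG}=M_1M_2-M_3^2 .
\]
Here $M_3$ is linear in $x_{22}$ with slope $\pm(4A^2-x_{11}^2)\neq0$, and $M_1,M_2$ are the two principal $3\times3$ minors that do not involve $x_{22}$. Explicitly,
\[
2AM_1=\Delta(4A^2-x_{11}^2)-\bigl(2Ax_{21}-x_{11}\Tr\bar z_1z_2\bigr)^2,
\]
and $M_2$ is given by the same formula with $x_{12}$ in place of $x_{21}$. As $x_{11}$ is not exceptional and $\Delta/|D|$ is a square, $M_1M_2\neq0$. So $p$ is a quadratic polynomial with distinct roots, and the sieve applies. This proves Claim~\ref{cl:line}.

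For each solution $\sX$, all but at most two of the matrices $\sX+t\sY$ with $0\le t\le T$ belong to $\mathcal X$. An element of $\mathcal X$ determines its class modulo $R$, hence $\sY$, so by Claim~\ref{cl:line} it arises in this way $O(T^{1/2}\log T)$ times. By Claim~\ref{cl:size} the number of solutions is at most $c^{1+3\alpha-1/16+o(1)}$. Since $8\alpha\le\frac1{16}$, this proves \eqref{eq:goal} and the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm:equi}}\label{sub:end}
If $d_1d_2=R$, then $((d_1/d_2).\Phi)(x_\beta)=\Phi(u(d_1^2\beta)a(y))$, and multiplication by $d_1^2$ permutes $\Lambda^*/J\cO$. Therefore
\[
\Avg_{\beta\in\Lambda^*/J\cO}\Phi(u(\beta)a(y))=\Avg_{\beta\in\Lambda^*/J\cO}\Psi(x_\beta).
\]
Put $\epsilon=\exp(-\kappa_2\cL)$ and $\cB'=\{\beta\in\cB:|\Psi(x_\beta)|>2\epsilon\}$. As $|\Psi|\le1$, it is enough to show that $|\cB'|\le c^{1-\alpha/5}$.

Let $\Gamma<\Gamma_{JR}$ be the image of the matrices in $\SL_2(\cO)$ that are diagonal modulo $JR$. It has covolume $R^4c^{o(1)}$. By Proposition~\ref{prop:ld}, the subset of $\Gamma\backslash G$ on which $|\Psi|>\epsilon$ has volume at most $c^{1-\alpha+3\delta+o(1)}=c^{1-\alpha/2+o(1)}$. By the Lipschitz bound there is a ball $B$ around the identity, of radius $c^{-o(1)}$ and at most $\frac12$, such that this subset contains $\Gamma x_\beta B$ for all $\beta\in\cB'$. So it contains the support of
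\[
\mathcal K(g)=\sum_{\beta\in\cB'}\sum_{\gamma\in\Gamma}\one_B(x_\beta^{-1}\gamma g).
\]
We have $\int_{\Gamma\backslash G}\mathcal K=|\cB'|\vol B$, and $\int_{\Gamma\backslash G}\mathcal K^2\ll c\vol B$ by Proposition~\ref{prop:pairs}. The Cauchy--Schwarz inequality gives $|\cB'|^2\le c^{2-\alpha/2+o(1)}$. This proves Theorem~\ref{thm:equi}, and with it Proposition~\ref{prop:lattice} and Theorem~\ref{thm:main}. \qed

\begin{thebibliography}{KWY26}

\bibitem[BD90]{BD} M.~Bertolini and H.~Darmon, \emph{Kolyvagin's descent and Mordell--Weil groups over ring class fields}, J. Reine Angew. Math. \textbf{412} (1990).

\bibitem[BM23]{BM} V.~Blomer and Ph.~Michel, \emph{The unipotent mixing conjecture}, J. Anal. Math. \textbf{151} (2023).

\bibitem[BTZ22]{BTZ} F.~Brumley, J.~Thorner and A.~Zaman, \emph{Zeros of Rankin--Selberg $L$-functions at the edge of the critical strip}, J. Eur. Math. Soc. \textbf{24} (2022).

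\bibitem[BT20]{BT} A.~Burungale and Y.~Tian, \emph{Horizontal non-vanishing of Heegner points and toric periods}, Adv. Math. \textbf{362} (2020).

\bibitem[CST14]{CST} L.~Cai, J.~Shu and Y.~Tian, \emph{Explicit Gross--Zagier and Waldspurger formulae}, Algebra Number Theory \textbf{8} (2014).

\bibitem[Chi02]{Chi} G.~Chinta, \emph{Analytic ranks of elliptic curves over cyclotomic fields}, J. Reine Angew. Math. \textbf{544} (2002).

\bibitem[Cor02]{Cor} C.~Cornut, \emph{Mazur's conjecture on higher Heegner points}, Invent. Math. \textbf{148} (2002).

\bibitem[CV07]{CV} C.~Cornut and V.~Vatsal, \emph{Nontriviality of Rankin--Selberg $L$-functions and CM points}, in: $L$-functions and Galois representations, London Math. Soc. Lecture Note Ser. 320, 2007.

\bibitem[DK25]{DK} A.~Dasgupta and R.~Khan, \emph{Upper bounds for analytic ranks of elliptic curves over cyclotomic fields}, arXiv:2502.19566.

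\bibitem[GJ78]{GJ} S.~Gelbart and H.~Jacquet, \emph{A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{11} (1978).

\bibitem[HY26]{HY} P.~Humphries and L.~Yang, \emph{Rankin--Selberg subconvexity via spectral reciprocity}, arXiv:2606.11451.

\bibitem[IK04]{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem[Jac10]{Jac} H.~Jacquet, \emph{Distinction by the quasi-split unitary group}, Israel J. Math. \textbf{178} (2010).

\bibitem[Kim26]{Kim} K.-S.~Kim, \emph{Mixing of ring class packets on quaternionic quotients}, arXiv:2612.43346.

\bibitem[KWY26]{KWY} W.~Kim, A.~Wieser and P.~Yang, \emph{Representations of binary quadratic forms by quaternary quadratic forms}, arXiv:2604.19437.

\bibitem[MV07]{MV} Ph.~Michel and A.~Venkatesh, \emph{Heegner points and non-vanishing of Rankin/Selberg $L$-functions}, in: Analytic number theory, Clay Math. Proc. 7, 2007.

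\bibitem[Nek07]{Nek1} J.~Nekov\'a\v r, \emph{The Euler system method for CM points on Shimura curves}, in: $L$-functions and Galois representations, London Math. Soc. Lecture Note Ser. 320, 2007.

\bibitem[Nek12]{Nek2} J.~Nekov\'a\v r, \emph{Level raising and anticyclotomic Selmer groups for Hilbert modular forms of weight two}, Canad. J. Math. \textbf{64} (2012).

\bibitem[Roh84]{Roh} D.~Rohrlich, \emph{On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math. \textbf{75} (1984).

\bibitem[ST19]{ST} K.~Soundararajan and J.~Thorner, \emph{Weak subconvexity without a Ramanujan hypothesis}, Duke Math. J. \textbf{168} (2019).

\bibitem[Tem11]{Tem} N.~Templier, \emph{A nonsplit sum of coefficients of modular forms}, Duke Math. J. \textbf{157} (2011).

\bibitem[Vat02]{Vat1} V.~Vatsal, \emph{Uniform distribution of Heegner points}, Invent. Math. \textbf{148} (2002).

\bibitem[Vat03]{Vat2} V.~Vatsal, \emph{Special values of anticyclotomic $L$-functions}, Duke Math. J. \textbf{116} (2003).

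\end{thebibliography}

\end{document}
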